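\documentclass[11pt, reqno, letterpaper]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\La}{\langle}
\newcommand{\Ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Gaussian isoperimetry for several sets]{The hill property and the Gaussian isoperimetric inequality for several sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
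How large can $k$ subsets of Gauss space be if they have to stay at prescribed distances from one another? For two sets the answer is the isoperimetric inequality of Borell and Sudakov--Tsirelson. We give the answer for any number of sets, any measures, and any distances that can be realized by $k$ points of a Euclidean space. The extremal sets are the cells of a power diagram, pulled apart. If the points are the vertices of a simplex, there are no other extremizers. The Gaussian multi-bubble inequality of Milman and Neeman is the limiting case in which the distances are equal and tend to zero. We write down a Bellman function, check that it solves a nonlinear PDE, and prove a maximum principle (a hill property) for this PDE. No regularity theory for minimal clusters is used.
\end{abstract}

\maketitle

\section{Introduction: separated sets and their Bellman function}
\label{intro}

This note starts from the hill property of Ivanisvili and Volberg \cite{IV}, which goes back to Borell \cite{Bo2} and Barthe--Huet \cite{BH}, and from the multi-bubble theorem of Milman and Neeman \cite{MN}. In \cite{IV} isoperimetric inequalities appear as maximum principles for Bellman functions. We develop such a principle for a problem whose extremal sets have corners.

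Throughout, $\gamma$ is the standard Gaussian measure and $\varphi$ is its density, in whatever dimension is needed, and $\Phi(t)=\gamma((-\infty,t])$. The letter $v$ stands for a $k$-tuple of distinct points $v_1,\dots,v_k\in\R^m$, and
$$
d_{ij}=|v_i-v_j|,\qquad e_{ij}=\frac{v_j-v_i}{d_{ij}}\,.
$$
Borel sets $A_1,\dots,A_k\subset\R^n$ are called \emph{$v$-separated} if
$$
|x-x'|\ge d_{ij}\qquad\text{for all } x\in A_i,\ x'\in A_j,\ i\neq j .
$$
The dimensions $n$ and $m$ are unrelated. We write $\gamma(A)=(\gamma(A_1),\dots,\gamma(A_k))$ and ask which vectors $\gamma(A)$ can occur.

\subsection{Model sets}
Given weights $\lambda_i>0$, put $g_i(y)=\lambda_i\varphi(y+v_i)$ for $y\in\R^m$. The convex polyhedra $P_i=\{g_i=\min_j g_j\}$ partition $\R^m$ up to a null set; they form a power diagram. Move the $i$-th cell by $v_i$:
\begin{equation}
\label{model}
K_i(\lambda,v)=P_i+v_i=\Big\{x:\ \La x,v_i-v_j\Ra\ge\log\frac{\lambda_i}{\lambda_j}+\frac{d_{ij}^2}{2}\ \text{ for all } j\ne i\Big\}.
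\end{equation}
For $x\in K_i$ and $x'\in K_j$ we get $\La x-x',v_i-v_j\Ra\ge d_{ij}^2$. So the sets $K_i$ are $v$-separated. Their measures are described by the Bellman function
\begin{equation}
\label{bell}
B(p,v)=\min_{\lambda\in\Lambda}\big(\lambda\cdot p-W(\lambda,v)\big),\qquad W(\lambda,v)=\int_{\R^m}\min_i\lambda_i\varphi(y+v_i)\,dy,
\end{equation}
where $p\in\R^k$ and $\Lambda=\{\lambda\in[0,1]^k:\sum\lambda_i=1\}$.

\subsection{The main result: the model sets are extremal}

\begin{theorem}
\label{main}
Let $A_1,\dots,A_k\subset\R^n$ be $v$-separated.
\begin{itemize}
\item[(i)] We have $B(\gamma(A),v)\le0$.
\item[(ii)] If all $\gamma(A_i)$ are positive, there are weights $\lambda_i>0$ such that
$$
\gamma(A_i)\le\gamma(K_i(\lambda,v))\qquad\text{for all } i=1,\dots,k .
$$
\item[(iii)] Let $v_1,\dots,v_k\in\R^{k-1}$ be affinely independent. Suppose that for some weights $\lambda_i>0$ we have $\gamma(A_i)\ge\gamma(K_i(\lambda,v))$ for all $i$. Then $n\ge k-1$, and one orthogonal transformation takes every $A_i$ to $K_i(\lambda,v)\times\R^{n-k+1}$, up to null sets.
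\end{itemize}
\end{theorem}

The bound (ii) is attained as soon as the points $v_i$ fit into $\R^n$, in particular whenever $n\ge k-1$. Taking for $v_i$ the coordinate vectors of $\R^k$ multiplied by $r/\sqrt2$, we obtain the following.

\begin{cor}
\label{equal}
Let $n\ge k-1$, $r>0$, $p_i>0$, and let $Z_1,\dots,Z_k$ be independent standard Gaussian variables. Sets $A_1,\dots,A_k\subset\R^n$ with $\gamma(A_i)\ge p_i$ and mutual distances at least $r$ exist if and only if for some $a\in\R^k$
$$
p_i\le\Pb\Big(Z_i-a_i\ge\max_{j\ne i}(Z_j-a_j)+\frac r{\sqrt2}\Big),\qquad i=1,\dots,k .
$$
In every dimension, $k$ sets at mutual distances at least $r$ satisfy
\begin{equation}
\label{minbound}
\min_i\gamma(A_i)\le\int_\R\Phi\Big(t-\frac r{\sqrt2}\Big)^{k-1}\varphi(t)\,dt .
\end{equation}
Up to null sets, equality holds only for the Voronoi cells of a centered regular simplex with the $r/2$-neighborhood of their boundaries removed.
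\end{cor}

\begin{remark}
Applying the classical isoperimetric inequality to each set separately gives only the bound $\Phi(\Phi^{-1}(1/k)-r/2)$. As $r\to\infty$ its logarithm is asymptotic to $-r^2/8$, against $-(k-1)r^2/(4k)$ in \eqref{minbound}.
\end{remark}

\begin{remark}
By taking preimages, (i) and (ii) extend to every image of a standard Gaussian measure under a $1$-Lipschitz map. By Caffarelli's theorem \cite{Ca} this includes all probability measures $e^{-U}dx$ with $\mathrm{Hess}\,U\ge I$.
\end{remark}

\subsection{The Bellman PDE and the hill property}
Let $F(p,v)$ be a $C^2$ function which depends on $v$ only through the distances $d_{ij}$ and has $F_{p_i}>0$. Write $F_{v_i}$ for its gradient in $v_i$, and put
\begin{equation}
\label{pde}
\cD F=\sum_{i}\La F_{v_i},v_i\Ra+\sum_{i,j}\frac{F_{p_ip_j}}{F_{p_i}F_{p_j}}\La F_{v_i},F_{v_j}\Ra .
\end{equation}
Our Bellman PDE is $\cD B=0$.

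We call $v$ a \emph{simplex} if it consists of $k$ affinely independent points of $\R^{k-1}$. The distance vectors $(d_{ij})_{i<j}$ of simplices fill an open set, and they are smooth coordinates on simplices modulo isometries. Fix $n$, and let $\cA$ be the set of pairs $(p,v)$, where $p\in[0,1]^k$ and $v$ is a simplex, for which there are $v$-separated sets in $\R^n$ with $\gamma(A_i)\ge p_i$ for all $i$.

\begin{theorem}[the hill property]
\label{hill}
Let $(p,v)\in\cA$ with all $p_i>0$, and let $F$ be as above in a neighborhood of $(p,v)$. If the restriction of $F$ to $\cA$ has a local maximum at $(p,v)$, then at this point
$$
\frac{\partial F}{\partial d_{ij}}\ge0\quad\text{for all } i<j,\qquad\text{and}\qquad \cD F\le0 .
$$
\end{theorem}

The maximum is taken over $v$ as well as over the sets. Thus our argument needs all simplices even to prove Corollary~\ref{equal}.

In Section~\ref{secB} we compute the derivatives of $B$. Section~\ref{secH} contains the proof of Theorem~\ref{hill}, and Section~\ref{secM} the proof of Theorem~\ref{main}. Earlier results are reviewed in Section~\ref{review}.

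\section{The Bellman function solves the PDE}
\label{secB}

Call $f=(f_1,\dots,f_k)$ a \emph{fractional partition} if the $f_i\ge0$ are Borel functions on $\R^m$ with $\sum f_i=1$. Put $q_i(f,v)=\int f_i(y)\varphi(y+v_i)\,dy$. The vectors $q(f,v)$ form a convex set, which is compact by weak-$*$ compactness in $L^\infty$. Also $W(\lambda,v)=\min_f\lambda\cdot q(f,v)$. The minimax theorem gives
\begin{equation}
\label{dual}
B(p,v)=\max_f\,\min_i\,\big(p_i-q_i(f,v)\big).
\end{equation}
Hence $B$ is nondecreasing in $p$, Lipschitz in $(p,v)$, and $B(p,v)\le\min_i p_i$. The function $W$ does not change under isometries of $\R^m$ or when $\R^m$ is embedded in a larger space. So $W$ and $B$ depend on $v$ only through the $d_{ij}$.

Now let $v$ be a simplex and let all $\lambda_i$ be positive. The cells $P_i$ are then simplicial cones with a common apex, and they depend smoothly on $(\lambda,v)$. Any two of them share a facet, on which $g_i=g_j$ and the outer normal of $P_i$ is $e_{ij}$. Put
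$$
S_{ij}=\int_{P_i\cap P_j}g_i\,d\mathcal H^{k-2}>0,\qquad (Lb)_i=\sum_{j\ne i}\frac{S_{ij}}{d_{ij}}(b_i-b_j).
$$
Here $b=(b_1,\dots,b_k)$ is a tuple of numbers or of vectors, and for tuples we write $\La b,b'\Ra=\sum\La b_i,b_i'\Ra$. The weighted graph Laplacian $L=L(\lambda,v)$ is positive definite on tuples with zero sum, and $L^{-1}$ denotes its inverse there.

\begin{lemma}
\label{der}
Let $v$ be a simplex, and suppose the minimum in \eqref{bell} is attained at a point $\lambda$ with all $\lambda_i>0$. Then $B$ is smooth near $(p,v)$,
$$
B_{p_i}=\lambda_i,\qquad B_{v_i}=(Lv)_i,\qquad \frac{\partial B}{\partial d_{ij}}=S_{ij},
$$
and for every tuple of vectors $\xi$ with $\sum\xi_i=0$,
\begin{equation}
\label{hess}
\sum_{i,j}\frac{B_{p_ip_j}}{\lambda_i\lambda_j}\La\xi_i,\xi_j\Ra=-\La L^{-1}\xi,\xi\Ra .
\end{equation}
In particular, $\cD B=\La Lv,v\Ra-\La L^{-1}Lv,Lv\Ra=0$.
\end{lemma}

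\begin{proof}
Let $q_i=\gamma(K_i(\lambda,v))$. Differentiating under the integral sign and using the divergence theorem, we get
$$
W_{\lambda_i}=q_i,\qquad W_{v_i}=\int_{P_i}\nabla g_i=\sum_{j\neq i}S_{ij}e_{ij}=-(Lv)_i .
$$
By \eqref{model}, increasing $\log\lambda_j$ moves the $j$-th facet of $K_i$ outwards with speed $1/d_{ij}$. Therefore, for fixed $v$,
\begin{equation}
\label{dq}
\lambda_i\,dq_i=-(L\,d\log\lambda)_i .
\end{equation}
Thus the convex function $-W(\cdot,v)$ has Hessian $(L_{ij}/\lambda_i\lambda_j)$. Its kernel is spanned by $\lambda$, so it is positive definite on the tangent space of $\Lambda$. The minimizer in \eqref{bell} is therefore unique and depends smoothly on $(p,v)$. It satisfies $p_i=q_i+B$, and $B_{p_i}=\lambda_i$, $B_{v_i}=-W_{v_i}$.

For any function of the distances,
\begin{equation}
\label{chain}
F_{v_i}=-\sum_{j\ne i}\frac{\partial F}{\partial d_{ij}}\,e_{ij}.
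\end{equation}
The vectors $e_{ij}$, $j\ne i$, are linearly independent, so $\partial B/\partial d_{ij}=S_{ij}$.

It is enough to prove \eqref{hess} for scalar $\xi_i$. Vary $p$ in the direction $h_i=\xi_i/\lambda_i$. Then $dB=\sum\xi_i=0$, so $dq=h$, and \eqref{dq} gives $\xi=-L\,d\log\lambda$. The second derivative of $B$ in this direction is $\sum h_i\,d\lambda_i=\La\xi,d\log\lambda\Ra=-\La L^{-1}\xi,\xi\Ra$.
\end{proof}

These are analogues of the formulas for the model profile in \cite{MN} and of Csik\'os's formula \cite{Cs} for the volume of a union of moving balls.

\section{The hill property: a random deformation of separated sets}
\label{secH}

A translation of the model by $\eps y$ moves the facet of $K_i$ that faces $K_j$ by $\eps\La y,e_{ij}\Ra$. We need to imitate this motion for arbitrary separated sets, which may lie in another dimension and may be very irregular. The next lemma does so. It also says that, for Gaussian $y$, the imitation keeps as much measure as a true random translation.

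\begin{lemma}
\label{deform}
Let $v$ be a simplex and let $A_1,\dots,A_k\subset\R^n$ be nonempty, closed and $v$-separated. For small $\eps>0$ there are sets $A_i^\eps(y)\subset\R^n$, $y\in\R^{k-1}$, which are the sections of open subsets of $\R^n\times\R^{k-1}$, with the following properties.
\begin{itemize}
\item[(a)] For every $y$ the sets $A_1^\eps(y),\dots,A_k^\eps(y)$ are $v$-separated.
\item[(b)] For $j\ne i$ we have $\dist(A_i^\eps(y),A_j)\ge d_{ij}-C\eps(1+|y|)$, with $C$ independent of $\eps$ and $y$. If $y$ and $\tau>\La y,e_{ij}\Ra$ are fixed, then $\dist(A_i^\eps(y),A_j)\ge d_{ij}-\eps\tau$ for all small $\eps$.
\item[(c)] Let $u_i(x)=\gamma\{z\in\R^n: x+\eps z\in A_i\}$ and $\tilde u_i(x)=\gamma\{y\in\R^{k-1}:x\in A_i^\eps(y)\}$. Then
$$
\int_{\R^n}(u_i-\tilde u_i)_+\,d\gamma=o(\eps^2).
$$
\end{itemize}
\end{lemma}

We first use the lemma and then prove it.

\subsection{The proof of Theorem \ref{hill}}
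Put $\lambda_i=F_{p_i}>0$ and $\kappa_{ij}=\partial F/\partial d_{ij}$, evaluated at $(p,v)$. Decreasing one distance slightly keeps us in $\cA$, so $\kappa_{ij}\ge0$. Choose closed $v$-separated sets with $\gamma(A_i)\ge p_i$. By maximality $\gamma(A)=p$. Put
$$
s=(1-\eps^2)^{-1/2},\qquad h_i(y)=\gamma\big(sA_i^\eps(y)\big)-p_i .
$$
By (a) we have $(p+h(y),sv)\in\cA$.

Let $X$ be standard Gaussian in $\R^n$. Then $\mathbb E\,u_i(X/s)=p_i$, and the density of $X/s$ is at most $s^n\varphi$. So (c) gives
\begin{equation}
\label{mean}
\int h_i\,d\gamma=\mathbb E\,\tilde u_i(X/s)-p_i\ge-o(\eps^2).
\end{equation}

\medskip
\noindent\emph{First order.} Replace only the set $A_i$ by $A_i^\eps(y)$, and keep the other sets. By (b), the resulting family is separated with distances $d_{ij}-\eps\tau_j$, $j\neq i$, the other distances being unchanged. Here we may always take $\tau_j=C(1+|y|)$. For fixed $y$ and small $\eps$ we may take any $\tau_j>\La y,e_{ij}\Ra$. Recall that $\cA$ is closed under decreasing $p$, and note that $|\gamma(sE)-\gamma(E)|\le C\eps^2$ for every Borel set $E$. Maximality of $F$ now gives
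\begin{equation}
\label{first}
h_i(y)\le C\eps(1+|y|),\qquad \limsup_{\eps\to0}\frac{\lambda_ih_i(y)}{\eps}\le\sum_{j\ne i}\kappa_{ij}\La y,e_{ij}\Ra=\La y,\xi_i\Ra,
\end{equation}
where $\xi_i=-F_{v_i}$ by \eqref{chain}. (The first bound is trivial when $\eps(1+|y|)$ is not small.)

By \eqref{first} and dominated convergence, the negative part of $\La y,\xi_i\Ra-\lambda_ih_i/\eps$ tends to zero in $L^1(\gamma)$. By \eqref{mean} the integral of this function is at most $o(1)$. So the function itself tends to zero in $L^1(\gamma)$. Along a sequence $\eps\to0$,
\begin{equation}
\label{conv}
\lambda_ih_i(y)/\eps\to\La y,\xi_i\Ra\qquad\text{for all $i$ and almost every } y .
\end{equation}

\medskip
\noindent\emph{Second order.} We claim that $\lambda\cdot h(y)\le C\eps^2(1+|y|)^2$. This is clear if $\eps(1+|y|)$ is not small, or if $\lambda\cdot h(y)\le 0$. Otherwise the first bound in \eqref{first} gives $|h(y)|\le C\eps(1+|y|)$. Then $F(p+h,sv)\le F(p,v)$, and the claim follows from Taylor's formula.

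At the points where \eqref{conv} holds, the same inequality and $s=1+\eps^2/2+O(\eps^4)$ give
$$
\limsup\frac{2\,\lambda\cdot h(y)}{\eps^2}\le-\sum_i\La F_{v_i},v_i\Ra-\sum_{i,j}\frac{F_{p_ip_j}}{\lambda_i\lambda_j}\La y,\xi_i\Ra\La y,\xi_j\Ra .
$$
Integrate in $y$. The claim allows us to use Fatou's lemma, and \eqref{mean} yields
\begin{equation}
\label{second}
\sum_i\La F_{v_i},v_i\Ra+\sum_{i,j}\frac{F_{p_ip_j}}{\lambda_i\lambda_j}\La\xi_i,\xi_j\Ra\le0 .
\end{equation}
Since $\xi_i=-F_{v_i}$, this is $\cD F\le0$. \qed

\subsection{The proof of Lemma \ref{deform}: construction}
Let $\rho_i=\dist(\cdot,A_i)$ and $E_{ij}=\{\rho_i\le\rho_j\}$. Since $\rho_i+\rho_j\ge d_{ij}$,
\begin{equation}
\label{balls}
\{\rho_i\le d_{ij}/2\}\subset E_{ij}\subset\{\rho_j\ge d_{ij}/2\}.
\end{equation}
The set $E_{ij}\cap E_{ji}$ is null. Indeed, at almost every point of it the gradients of $\rho_i^2$ and $\rho_j^2$ exist and agree, and this would give a common nearest point in $A_i$ and $A_j$. Define
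$$
H_{ij}(w)=\{z\in\R^n:w+\eps z\in E_{ij}\},\qquad
\theta_{ij}(x)=\min_{|w-x|\le d_{ij}/2}\Phi^{-1}\big(\gamma(H_{ij}(w))\big).
$$
By \eqref{balls}, $0<\gamma(H_{ij}(w))<1$, so the $\theta_{ij}$ are finite and continuous. Put
$$
A_i^\eps(y)=\{x:\ \theta_{ij}(x)+\La y,e_{ij}\Ra>0\ \text{ for all } j\ne i\}.
$$
The device of applying $\Phi^{-1}$ to a heat flow is familiar from \cite{BL,Bo2}.

\medskip
\noindent\emph{Property} (a). Suppose $x\in A_i^\eps(y)$, $x'\in A_j^\eps(y)$ and $|x-x'|\le d_{ij}$. The midpoint $w$ is admissible for both points, and $\gamma(H_{ij}(w))+\gamma(H_{ji}(w))=1$. So $\theta_{ij}(x)+\theta_{ji}(x')\le0$. On the other hand, this sum is positive because $e_{ji}=-e_{ij}$.

\medskip
\noindent\emph{Property} (b). Suppose $x\in A_i^\eps(y)$, $a\in A_j$ and $|x-a|\le d_{ij}-\eps\tau$, where $\eps\tau\le d_{ij}/2$. Choose $w$ with $|w-x|\le d_{ij}/2$ and $|w-a|\le d_{ij}/2-\eps\tau$. By \eqref{balls},
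$$
\Phi(-\La y,e_{ij}\Ra)<\gamma(H_{ij}(w))\le\gamma\{z:|w-a+\eps z|\ge d_{ij}/2\}.
$$
The right side increases with $|w-a|$. For fixed $\tau$ it is therefore at most $\Phi(-\tau)+o(1)$, uniformly in $x$ and $a$. This proves the second assertion. The right side is also at most $\gamma\{|z|\ge\tau\}$, whence $\tau\le C(1+|y|)$. If $|x-a|<d_{ij}$, we apply this with $\tau=(d_{ij}-|x-a|)/(2\eps)$ and get the first assertion.

\subsection{The proof of Lemma \ref{deform}: corners}
It remains to prove (c). Fix $i$ and drop it from $u_i,\tilde u_i,d_{ij},e_{ij},\theta_{ij}$. Put $R=\log(1/\eps)$. Constants below depend only on $n$ and $v$. We call a quantity \emph{negligible} if it is $O(\eps^3)$ uniformly in $x$. For example, $\gamma\{|z|>R\}$ is negligible.

If $\rho_i(x)>\eps R$, then $u(x)$ is negligible. So fix $x$ with $\rho_i(x)\le\eps R$. Let $w_j$ attain the minimum in $\theta_j=\theta_j(x)$, and let $H_j=H_{ij}(w_j)$. Thus $\gamma(H_j)=\Phi(\theta_j)$. If $x+\eps z\in A_i$, then $\rho_i(w_j+\eps z)\le d_j/2$, so $z\in H_j$. Hence
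$$
u(x)\le\gamma\Big(\bigcap_{j\ne i}H_j\Big),\qquad \tilde u(x)=\gamma\{y:\La y,e_j\Ra\le\theta_j\text{ for all }j\ne i\}.
$$

Call $j$ \emph{active} if $\rho_j(w_j)\le d_j/2+3\eps R$, and let $J$ be the set of active indices. We have $\rho_i(w_j)\le d_j/2+\eps R$. So for an inactive $j$ the set $H_j$ contains the ball $\{|z|\le R\}$, and $\Phi(-\theta_j)$ is negligible. Up to a negligible term, $u(x)-\tilde u(x)$ is therefore at most
$$
D=\gamma\Big(\bigcap_{j\in J}H_j\Big)-\gamma\{y:\La y,e_j\Ra\le\theta_j\text{ for all }j\in J\}.
$$
If $|J|\le1$, then $D=0$. Assume $|J|\ge2$. For $j\in J$ let $a_j\in A_j$ be a point nearest to $w_j$, and let $\nu_j=(a_j-x)/|a_j-x|$. Then
\begin{equation}
\label{contact}
d_j-\eps R\le\rho_j(x)\le|a_j-x|\le d_j+3\eps R .
\end{equation}

\medskip
\noindent{\bf Step 1: $H_j$ is almost a half-space.} Let $j\in J$ and $|w-w_j|\le\eps R$. Let $a\in A_i$ be nearest to $x$, and let $\alpha\in A_i$, $\alpha'\in A_j$ be nearest to $w$. The four points $a,\alpha,a_j,\alpha'$ lie within $d_j/2+4\eps R$ of $w$. Each of the segments $[a,a_j]$, $[\alpha,a_j]$, $[a,\alpha']$ has length at least $d_j$. By the parallelogram law, their midpoints are within $C\sqrt{\eps R}$ of $w$. Thus $\alpha$, $\alpha'$ and $w$ are within $C\sqrt{\eps R}$ of $a$, $a_j$ and $(a+a_j)/2$, respectively. For almost every such $w$ it follows that
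$$
\nabla(\rho_i-\rho_j)(w)=\frac{w-\alpha}{|w-\alpha|}-\frac{w-\alpha'}{|w-\alpha'|}=2\nu_j+O(\sqrt{\eps R}).
$$
Integrating, we find a number $\beta_j$ such that, inside the ball $\{|z|\le R\}$,
\begin{equation}
\label{sandwich}
\{\La z,\nu_j\Ra\le\beta_j-\eps^{1/3}\}\subset H_j\subset\{\La z,\nu_j\Ra\le\beta_j+\eps^{1/3}\}.
\end{equation}
Since $\gamma(H_j)=\Phi(\theta_j)$, the set $H_j$ differs from $\{\La z,\nu_j\Ra\le\theta_j\}$ by a set of measure $O(\eps^{1/3})$.

\medskip
\noindent{\bf Step 2: comparison of angles.} For distinct $j,l\in J$ we have $|a_j-a_l|\ge d_{jl}$. By \eqref{contact} and the law of cosines,
\begin{equation}
\label{angle}
\La\nu_j,\nu_l\Ra\le\La e_j,e_l\Ra+C\eps R .
\end{equation}
This is the comparison that underlies Kirszbraun's extension theorem, and it has the sign required by Slepian's inequality \cite{Sl}.

We use the latter in Plackett's form \cite{Pl}. Let $(Y_j)$ be a centered Gaussian vector with unit variances and nondegenerate covariance $\Gamma$. The derivative of $\Pb(Y_j\le\theta_j\text{ for all }j)$ in the entry $\Gamma_{jl}=\Gamma_{lj}$ equals the density of $(Y_j,Y_l)$ at $(\theta_j,\theta_l)$ times the conditional probability of the remaining inequalities. So it lies between $0$ and $(2\pi)^{-1}(1-\Gamma_{jl}^2)^{-1/2}$.

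Interpolate linearly from the nondegenerate matrix $(\La e_j,e_l\Ra)$ to $(\La\nu_j,\nu_l\Ra)$. By \eqref{angle}, an entry that increases does so by at most $C\eps R$, and hence stays away from $\pm1$. Together with Step~1 this gives
\begin{equation}
\label{small}
D\le C\eps^{1/3}.
\end{equation}

\medskip
\noindent{\bf Step 3: corners occupy little measure.} Let $\cN$ be the closed set of all $x$ for which there are distinct $j,l\ne i$ and points $a_j\in A_j$, $a_l\in A_l$ satisfying \eqref{contact} and $|\nu_j+\nu_l|\ge R^{-3}$. By \eqref{angle} we also have $|\nu_j-\nu_l|\ge c>0$. (In particular $\cN$ is empty if $n=1$.) We claim that
\begin{equation}
\label{codim}
\gamma(\cN)\le C\eps^2R^{C}.
\end{equation}

Fix $j,l$ and tile $\R^n$ by closed cubes of side $\sigma=R^{-4}$. Sort the points $x\in\cN$ into groups according to the three cubes that contain $x$, $a_j-x$ and $a_l-x$. Let $x$ and $x+h$ be in one group. By \eqref{contact}, $|a_j-x-h|\ge d_j-\eps R$, and so
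$$
\La a_j-x,h\Ra\le C\eps R+|h|^2/2 .
$$
The same holds with the two points exchanged. If $\nu_j^0,\nu_l^0$ are the directions at one fixed point of the group, we obtain
$$
|\La\nu_j^0,h\Ra|+|\La\nu_l^0,h\Ra|\le C\eps R+C\sigma|h| .
$$
For $h$ in the plane spanned by $\nu_j^0$ and $\nu_l^0$ the left side is at least $cR^{-3}|h|$. Hence $|h|\le C\eps R^4$. By Fubini's theorem the group has Lebesgue measure at most $C\eps^2R^8\sigma^{n-2}$. Each cube contains at most $C\sigma^{-2n}$ groups. Summing over the cubes with the Gaussian weight gives \eqref{codim}.

By \eqref{small} and \eqref{codim}, the set $\cN$ contributes $O(\eps^{7/3}R^C)=o(\eps^2)$ to the integral in (c).

\medskip
\noindent{\bf Step 4: thin slabs.} Let $x\notin\cN$. Three unit vectors cannot be pairwise almost opposite. So $J=\{j,l\}$ and $|\nu_j+\nu_l|<R^{-3}$. We show that $D_+$ is negligible.

Put $\zeta=\La z,\nu_j\Ra$. In the ball $\{|z|\le R\}$ we have $|\La z,\nu_l\Ra+\zeta|\le R^{-2}$. Outside this ball replace $H_j$ and $H_l$ by $\{\zeta\le\beta_j\}$ and $\{-\zeta\le\beta_l\}$. Call the new sets $H$ and $H'$, and write their measures as $\Phi(\theta)$ and $\Phi(\theta')$. With $\eta=4R^{-2}$, \eqref{sandwich} gives
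$$
\{\zeta\le\theta-\eta\}\subset H\subset\{\zeta\le\theta+\eta\},\qquad
\{-\zeta\le\theta'-\eta\}\subset H'\subset\{-\zeta\le\theta'+\eta\}.
$$
Up to a negligible term, $D$ equals
$$
D'=\gamma(H\cap H')-\Pb(Y\le\theta,\,Y'\le\theta'),
$$
where $Y,Y'$ are jointly Gaussian, standard, and have correlation $r=\La e_j,e_l\Ra\in(-1,1)$.

By inclusion--exclusion, $D'$ does not change if we pass to the complements of $H,H'$ and change the signs of $\zeta,\theta,\theta'$. We may also exchange the two sets. So assume $\theta+\theta'\le0$ and $\theta\le0$. If $\theta<-R$, then $\gamma(H)$ is negligible. If $\theta+\theta'<-2\eta$, then $H\cap H'$ is empty. In the remaining case $H\cap H'\subset\{|\zeta-\theta|\le\eta\}$, so
$$
\gamma(H\cap H')\le CR^{-2}\varphi(\theta).
$$
The event $\theta-R^{-1}\le Y\le\theta$ has probability at least $cR^{-1}\varphi(\theta)$. On it $rY\le|\theta|+R^{-1}\le\theta'+1$. So, given $Y$ in this range, $Y'\le\theta'$ holds with probability at least $\Phi(-1/\sqrt{1-r^2})$. Therefore $\Pb(Y\le\theta,Y'\le\theta')\ge cR^{-1}\varphi(\theta)$, and $D'\le0$ for small $\eps$. This completes the proof of Lemma~\ref{deform}. \qed

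\section{From the hill property to the isoperimetric inequality}
\label{secM}

We prove Theorem~\ref{main}(i) by induction on $k$. For $k=1$ it reads $\gamma(A_1)-1\le0$. Let $k\ge2$, and assume (i) for fewer than $k$ sets.

\subsection{A counterexample cannot degenerate}

\begin{lemma}
\label{compact}
Let $0<t<1$ and $\eta>0$. There are $c,C>0$ with the following property. If $(p,v)\in\cA$ and $B(p,tv)\ge\eta$, then $c\le d_{ij}\le C$, every minimizer $\lambda$ in the definition of $B(p,tv)$ has all $\lambda_i\ge c$, and $c\le L(\lambda,tv)\le C$ on tuples with zero sum.
\end{lemma}

\begin{proof}
Let $A$ be a family for $(p,v)$. By \eqref{dual} there is an optimal fractional partition $f$, and
\begin{equation}
\label{excess}
\gamma(A_i)\ge q_i(f,tv)+\eta\qquad\text{for all } i .
\end{equation}
In particular all the $A_i$ meet a fixed ball, so $d_{ij}\le C$. We normalize $\sum v_i=0$.

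Suppose $\min d_{ij}\to0$ along a sequence of such data. Pass to a subsequence along which $v$ converges, and group the indices according to the limit of $v_i$. There are fewer than $k$ groups; let $v'$ be the tuple of distinct limits. In each group take the union of the disjoint sets $A_i$ and the sum of the $f_i$. Since $t<1$, the unions are eventually $tv'$-separated. By \eqref{excess} and \eqref{dual}, the value of $B$ at their measures and at $tv'$ is at least $\eta-o(1)$. This contradicts the induction hypothesis. So $d_{ij}\ge c$.

For $j\ne i$ the Cauchy--Schwarz inequality gives
$$
\int f_i(y)\varphi(y+tv_j)\,dy\le e^{d_{ij}^2/2}\,q_i(f,tv)^{1/2}.
$$
If the right side were smaller than $\eta$, we could discard $A_i$, add $f_i$ to $f_j$, and contradict the induction hypothesis again. So $q_i(f,tv)\ge c$ for all $i$.

The pair $(\lambda,f)$ is a saddle point, so $f$ minimizes $\lambda\cdot q(f,tv)$. Thus $f_i$ vanishes almost everywhere outside the set where $\lambda_i\varphi(y+tv_i)$ is minimal. No $f_i$ is zero almost everywhere, so all $\lambda_i$ are positive, and $f_i$ is the indicator of the cell $P_i$ of $(\lambda,tv)$. Hence $\gamma(K_i(\lambda,tv))\ge c$. By \eqref{model} this bounds all ratios $\lambda_i/\lambda_j$, and so $\lambda_i\ge c$.

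We have $S_{ij}\le1$, so $L\le C$. There is a fixed ball in which every $P_i$ has volume at least $c$ and every $g_i$ is at least $c$. By the relative isoperimetric inequality in that ball, $\sum_{i\in I,\,j\notin I}S_{ij}\ge c$ for every nonempty proper set $I$ of indices. So the pairs with $S_{ij}\ge c/k^2$ form a connected graph. This gives the lower bound for $L$.
\end{proof}

\subsection{The proof of Theorem \ref{main}: the inequality}
Suppose $B(\gamma(A),v)>0$ for a $v$-separated family. Contract $v$ slightly, and then move its points by much smaller amounts in new, mutually orthogonal directions. The points become affinely independent, the sets remain separated, and $B$ remains positive. So we may assume that $v$ is a simplex. By continuity, for some $t\in(0,1)$,
$$
B_*=\sup_{(p,v)\in\cA}B(p,tv)>0 .
$$
For small $\delta>0$ we maximize
$$
F(p,v)=B(p,tv)+\delta\log\Vol(v)
$$
over the part of $\cA$ where $B(p,tv)\ge B_*/2$. Here $\Vol(v)$ is the volume of the simplex. Lemma~\ref{compact} applies with $\eta=B_*/2$, and its constants do not depend on $\delta$.

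The maximum is attained. Indeed, along a maximizing sequence the distances are bounded, and $\Vol(v)$ is bounded below because $B\le1$. So, after a translation of $v$, we may assume that $(p,v)$ converges and that the limit of $v$ is a simplex. The corresponding sets meet a fixed ball, so we may also assume that their distance functions converge locally uniformly. The zero sets of the limit functions are separated with the limit distances. By Fatou's lemma their measures are at least the limits of the $p_i$. So the limit pair belongs to $\cA$.

As $\delta\to0$ the maximal value is at least $B_*-o(1)$, while $\log\Vol(v)\le C$. So for small $\delta$ the maximum point has $B(p,tv)>B_*/2$. It is then a local maximum of $F$ on $\cA$. By Lemmas~\ref{der} and~\ref{compact}, Theorem~\ref{hill} applies at this point.

Let $\omega_i$ be the gradient of the $i$-th barycentric coordinate of the simplex $v$. It is also the gradient of $\log\Vol(v)$ in $v_i$. We have
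$$
\sum_i\omega_i=0,\qquad\La\omega,v\Ra=k-1,\qquad\La\omega_i,v_i-v_j\Ra=1\quad(j\ne i).
$$
Put $L=L(\lambda,tv)$ and $\kappa_{ij}=\partial F/\partial d_{ij}\ge0$. By Lemma~\ref{der} and \eqref{chain},
$$
F_{v_i}=t^2(Lv)_i+\delta\omega_i=\sum_{j\ne i}\frac{\kappa_{ij}}{d_{ij}}(v_i-v_j).
$$
Take the scalar product of this identity first with $v$ and then with $\omega$:
$$
\sum_{i<j}\kappa_{ij}d_{ij}=t^2\La Lv,v\Ra+\delta(k-1),\qquad
2\sum_{i<j}\frac{\kappa_{ij}}{d_{ij}}=t^2\tr L+\delta|\omega|^2 .
$$
The first equality shows that the $\kappa_{ij}$ are bounded. The second then gives $\delta|\omega|^2\le C$, that is, $|\delta\omega|\le C\sqrt\delta$. So the effect of the barrier is small even if the simplex is almost flat. By \eqref{hess} and Lemma~\ref{compact},
\begin{align*}
\cD F&=\La t^2Lv+\delta\omega,v\Ra-\La L^{-1}(t^2Lv+\delta\omega),\,t^2Lv+\delta\omega\Ra\\
&=(t^2-t^4)\La Lv,v\Ra+O(\sqrt\delta).
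\end{align*}
Since $\La Lv,v\Ra\ge c$, this is positive for small $\delta$. That contradicts Theorem~\ref{hill}, and (i) is proved.

\medskip
To prove (ii), put $p=\gamma(A)$ and minimize $\lambda\cdot p/W(\lambda,v)$ over the relative interior of $\Lambda$. The minimum $\mu$ is attained, because $W\le\min_i\lambda_i$ and $\lambda\cdot p\ge\min_ip_i>0$. The ratio is homogeneous of degree zero. Also $W_{\lambda_i}=\gamma(K_i(\lambda,v))$ for any distinct points $v_i$, since the sets $\{g_i=g_j\}$ are null. So at the minimum $p_i=\mu\,\gamma(K_i(\lambda,v))$ for all $i$. By (i) there is $\lambda'\in\Lambda$ with $0<\lambda'\cdot p\le W(\lambda',v)$. This $\lambda'$ is interior, and so $\mu\le1$. \qed

\subsection{The proof of Theorem \ref{main}: the case of equality}
Normalize $\lambda\in\Lambda$ and put $p_i=\gamma(K_i(\lambda,v))>0$. Then $\lambda'\cdot p\ge W(\lambda',v)$ for all $\lambda'\in\Lambda$, with equality at $\lambda$. So $B(p,v)=0$ and Lemma~\ref{der} applies. By (i), $(p,v)$ is a maximum point of $B$ on $\cA$. In particular $\gamma(A)=p$.

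Let $X_1,\dots,X_k$ be smooth vector fields on $\R^n$, each constant outside a compact set. Suppose that for small $\eps>0$ the sets $(\mathrm{id}+\eps X_i)(A_i)$ are at distances at least $d_{ij}-\eps\tau_{ij}$. Differentiating $B\le 0$ at $\eps=0$, we get
\begin{equation}
\label{var}
\sum_i\lambda_i\int_{A_i}\Div(\varphi X_i)\,dx\le\sum_{i<j}S_{ij}\tau_{ij}.
\end{equation}
Put $M_i=\lambda_i\int_{A_i}x\,d\gamma$. For constant fields $X_i=-b_i$, inequality \eqref{var} gives
$$
\La M,b\Ra\le\sum_{i<j}S_{ij}|b_i-b_j| .
$$
Taking all $b_i$ equal, we see that $\sum M_i=0$. From now on $b=L^{-1}M$.

\medskip
\noindent\emph{The tuple $b$ is congruent to $v$.} Let $s=(1-\eps^2)^{-1/2}$ and $z\in\R^n$. The sets $s(A_i-\eps z)$ are $sv$-separated, and
$$
h_i(z)=\gamma(s(A_i-\eps z))-p_i=\eps\La z,M_i\Ra/\lambda_i+O(\eps^2(1+|z|^2)).
$$
Also $\int h_i\,d\gamma=0$ and $|h_i(z)|\le C\eps(1+|z|)$. So the second order part of the proof of Theorem~\ref{hill} applies with $F=B$ and $\xi=M$. By \eqref{second} and \eqref{hess}, $\La Lv,v\Ra\le\La L^{-1}M,M\Ra=\La M,b\Ra$. Therefore
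\begin{align*}
\sum_{i<j}\frac{S_{ij}}{d_{ij}}\big(|b_i-b_j|-d_{ij}\big)^2
&=\La M,b\Ra-2\sum_{i<j}S_{ij}|b_i-b_j|+\La Lv,v\Ra\\
&\le\La Lv,v\Ra-\La M,b\Ra\le0 .
\end{align*}
All $S_{ij}$ are positive, so $|b_i-b_j|=d_{ij}$. In particular $n\ge k-1$ and $\La M,b\Ra=\sum_{i<j}S_{ij}d_{ij}$.

\medskip
\noindent\emph{The sets $Q_i=A_i-b_i$ cover $\R^n$.} Let $Y$ be a smooth, compactly supported, $1$-Lipschitz vector field. For $N>0$ put $X_i(x)=Y(x-b_i)-Nb_i$. Let $x\in A_i$ and $x'\in A_j$, and write
$$
d=d_{ij},\qquad\nu=\frac{x-x'}{|x-x'|},\qquad\varrho=|d\nu-(b_i-b_j)| .
$$
Then $\La b_i-b_j,\nu\Ra=d-\varrho^2/(2d)$ and $|Y(x-b_i)-Y(x'-b_j)|\le|x-x'|-d+\varrho$. For $\eps<1$ it follows that
$$
\La x+\eps X_i(x)-x'-\eps X_j(x'),\nu\Ra\ge d-\eps Nd+\eps\Big(\frac{N\varrho^2}{2d}-\varrho\Big)\ge d-\eps\Big(N+\frac1{2N}\Big)d .
$$
Apply \eqref{var}. The terms proportional to $N$ cancel. Let $N\to\infty$, and then replace $Y$ by $-Y$. With $g_i(y)=\lambda_i\varphi(y+b_i)$ on $\R^n$, we obtain
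$$
\sum_i\int_{Q_i}\Div(g_iY)\,dy=0 .
$$
So $g=\sum g_i\mathbf 1_{Q_i}$ has weak gradient $\sum\mathbf 1_{Q_i}\nabla g_i$. In particular $g$ has a locally Lipschitz version, and $|\nabla g|\le(C+|y|)g$ almost everywhere. The functions $\log(g+\eta)$ are then locally Lipschitz uniformly in $\eta>0$. Since $g$ is not identically zero, it is positive everywhere. Thus the $Q_i$ cover $\R^n$ up to a null set, and $g\ge\min_ig_i$.

Finally,
$$
\int g=\lambda\cdot p=W(\lambda,v)=W(\lambda,b)=\int\min_ig_i .
$$
So $g=\min_i g_i$ almost everywhere, and $A_i=K_i(\lambda,b)$ up to null sets. By \eqref{model} these sets depend only on $\lambda$ and the differences $b_i-b_j$. Since $b$ is congruent to $v$, this proves (iii). \qed

\section{Short review of related inequalities}
\label{review}

\subsection*{Two sets}
For $k=2$ the sets $K_1,K_2$ are opposite half-spaces, and Theorem~\ref{main} reads
$$
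\Phi^{-1}(\gamma(A_1))+\Phi^{-1}(\gamma(A_2))+\dist(A_1,A_2)\le0 .
$$
This is the Gaussian isoperimetric inequality of Borell \cite{Bo1} and Sudakov--Tsirelson \cite{ST}. It was not used above.

\subsection*{Separation distance}
The largest mutual distance of $k$ sets with measures at least $p_1,\dots,p_k$ is Gromov's separation distance \cite[Chapter~$3\frac12$]{Gr}. Chung, Grigor'yan and Yau \cite{CGY} bounded it through higher eigenvalues of the Laplacian. Gozlan and Herry \cite{GH} proved related concentration inequalities for several sets. Those estimates hold in general spaces and do not identify extremal sets. Corollary~\ref{equal} determines the separation distance of Gauss space exactly for $k\le n+1$. We know of no earlier exact result of this kind for $k\ge3$.

\subsection*{Multi-bubble theorems}
Milman and Neeman \cite{MN} proved that, for $k\le n+1$, the partitions of $\R^n$ into $k$ cells of given Gaussian measures with the least Gaussian area of interfaces are the Voronoi partitions of $k$ equidistant points. This is the closest earlier result. The Laplacian of interface areas, the parallel displacement of interfaces, and a maximum principle combined with induction on $k$ all come from their paper. Their proof rests on the regularity theory of minimal clusters. Here its place is taken by Lemma~\ref{deform} and by the variation of $v$.

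A Gaussian double bubble theorem with unequal weights appears in \cite{Qi}. The spherical and Euclidean multi-bubble conjectures are proved in the recent preprints \cite{Wa,Cr1,Cr2} by means of a sharp inequality for the first moments of the cells. In \cite{Wa,Cr2} that inequality comes from concavity in the Gram matrix of the sites, so the sites are varied there as well. All these results concern perimeter.

The inequality of \cite{MN} is the infinitesimal form of Theorem~\ref{main}. Let us check this for a polyhedral partition $\Omega$ with cells of positive measure and total Gaussian interface area $\mathrm{Per}(\Omega)$. Remove the $\eps/2$-neighborhood of the interfaces. The remaining sets $A_i$ are at mutual distances at least $\eps$, and $\sum\gamma(A_i)=1-\eps\,\mathrm{Per}(\Omega)+o(\eps)$. Let $v$ be a regular simplex with unit edges. By (ii), $\gamma(A_i)\le\gamma(P_i^\eps+\eps v_i)$, where $P^\eps$ is a translate of the Voronoi partition of $v$. It follows that $\gamma(P_i^\eps)\to\gamma(\Omega_i)$. Along a sequence, $P^\eps$ therefore tends to a translate $P$ with $\gamma(P_i)=\gamma(\Omega_i)$. By the divergence theorem,
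$$
\sum_i\gamma(P_i^\eps+\eps v_i)=1-\eps\,\mathrm{Per}(P^\eps)+O(\eps^2).
$$
Hence $\mathrm{Per}(\Omega)\ge\mathrm{Per}(P)$.

For two sets one can go back from perimeter to distance by integration. For three sets this breaks down: the eroded cells no longer form a partition, and the naively integrated statement is false. Indeed, split the plane into three parts of measure $1/3$ and remove the $r$-neighborhood of the interfaces. For three equal sectors, which have the least perimeter, the remaining measure is at most $e^{-2r^2/3}$. For two parallel cuts it is at least $2\Phi(\Phi^{-1}(1/3)-r)$, which is larger when $r$ is large. This is why Theorem~\ref{main} compares the whole vector $\gamma(A)$ with a family of models.

\subsection*{The sphere and the discrete cube}
The proof above is specific to Gauss space. We do not know the sharp analogue of Theorem~\ref{main} on the sphere, which would extend L\'evy's inequality to several sets. Heilman \cite{He} raised the question of a version of Harper's inequality for several sets, in connection with elections whose votes are corrupted by an adversary. Corollary~\ref{equal} is a Gaussian counterpart of such an inequality; it does not settle the discrete question.

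\end{document}
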